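# Lyapunov spectra under fractional noise: simplicity, non-randomness and limit laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a Furstenberg theory for differential equations driven by fractional Brownian motion with any Hurst index $H\in(1/4,1)$. For autonomous linear equations we prove the analogue of the Guivarc'h–Raugi and Gol'dsheid–Margulis simplicity theorems. We also determine the fluctuations, which are Gaussian or of Hermite type according to how the exponents respond to a constant drift in the noise. For nonautonomous equations we prove that the spectrum is always non-random, answering a question of Cong, Duc and Hong. Under a controllability condition we obtain a formula for the exponents, uniform gaps and a criterion for Lyapunov regularity. For nonlinear equations, a Hörmander condition implies simple spectrum, and hence a positive exponent for incompressible flows.

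## 1. Introduction

Let $B=(B^1,\dots,B^m)$ be a two-sided fractional Brownian motion (fBm) with independent components and Hurst index $H\in(1/4,1)$. Consider the $d\times d$ system
$$d\Phi=A_0(t)\Phi\,dt+\sum_{i=1}^m A_i(t)\Phi\,dB^i_t. \tag{1}$$
It is understood in the Young sense if $H>1/2$, and in the geometric rough path sense otherwise. We assume that $A_0$ is measurable and locally bounded, and that $A_1,\dots,A_m$ are continuous with locally finite $q$-variation, where $H+1/q>1$.

Write $\Phi_{s,t}$ for the transition matrix from $s$ to $t$, put $\Phi_t=\Phi_{0,t}$, and let $s_1\ge\dots\ge s_d$ denote singular values. The Lyapunov exponents are
$$\lambda_k=\inf_{\dim V=d-k+1}\ \sup_{v\in V}\ \limsup_{t\to\infty}\frac1t\log|\Phi_tv|.$$
The spectrum is *simple* if they are distinct. The system is *Lyapunov regular* if they are finite and $\sum_k\lambda_k=\liminf t^{-1}\log\det\Phi_t$.

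### Previous results

Cong, Duc and Hong [CDH] introduced this spectrum for Young equations. They showed that it is non-random for autonomous, periodic and regular triangular systems, and left the general case open. For Brownian noise, non-randomness is due to Cong [Co].

For i.i.d. matrices, and hence for constant coefficients when $H=1/2$, positivity of the top exponent is due to Furstenberg [Fu]. Simplicity is due to Guivarc'h–Raugi [GR] and Gol'dsheid–Margulis [GM], and the central limit theorem to Le Page [LP]; see also [BQ]. Bougerol [Bo] and Baxendale [Ba] treat Markov systems and Brownian flows. For general stationary sequences, Ledrappier's criterion [Le] separates the two extreme exponents. The simplicity criterion of Avila and Viana [AV] requires a product structure between past and future, which is not available for fBm.

In the nonstationary setting, Goldsheid [Go] and Gorodetski–Kleptsyn [GK] proved exponential growth, and [GK] gives a law of large numbers for independent matrices in $SL_2$. Uniform gaps between all singular values are known for bounded sequences perturbed by independent, absolutely continuous additive noise [AFGQ, BDQ].

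For fractional noise, Blessing Neamțu and Ghani Varzaneh [BG] recently proved that large additive noise makes the top exponent of a dissipative equation negative. They point out that the Markovian tools based on Furstenberg's theorem break down, and leave chaos to future work. To my knowledge, the four theorems below are new for every $H\neq1/2$.

### Autonomous linear equations

Suppose the $A_i$, $0\le i\le m$, are constant and generate a semisimple Lie algebra $\mathfrak g$. Let $G$ be the corresponding connected linear group and $\kappa:G\to\mathfrak a^+$ its Cartan projection. For $G=SL_d(\mathbb R)$, $\kappa=(\log s_1,\dots,\log s_d)$.

By the subadditive ergodic theorem, the deterministic *Lyapunov vector* $\Lambda=\lim\kappa(\Phi_t)/t$ exists almost surely and in $L^1$. The exponents are the values at $\Lambda$ of the restricted weights of $\mathbb R^d$.

**Theorem 1 (simplicity).** *The vector $\Lambda$ lies in the open Weyl chamber. In particular, $\lambda_1>0$ if $G$ is noncompact, and the spectrum is simple if $\mathfrak g=\mathfrak{sl}_d(\mathbb R)$ or $\mathfrak{sp}_d(\mathbb R)$.*

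Semisimplicity is not a serious restriction. The exponents of any autonomous system are those of its irreducible subquotients. On each of these, the generated Lie algebra is semisimple up to real or complex scalars.

For $h\in\mathbb R^m$, let $\Lambda(h)$ be the Lyapunov vector obtained by replacing $B_t$ with $B_t+ht$. Let $J$ be the largest integer $j\ge0$ with $j(1-H)<1/2$. For an interval $I$, put $W_I^{(0)}=|I|$ and
$$W_I^{(j)}=\lim\sum_{[s,t]}(t-s)^{1-j}:\!(B_t-B_s)^{\otimes j}\!:\,,\qquad 1\le j\le J.$$
The colons denote Wick products, and the limit is taken in $L^2$ over partitions of $I$ with mesh tending to zero. It exists because $|s-t|^{j(2H-2)}$ is locally integrable. The process $W^{(j)}_T=W^{(j)}_{[0,T]}$ is the Hermite process of order $j$ [DM, Ta], self-similar with index $1-j(1-H)$. Thus $W^{(1)}=B$, and $W^{(2)}$ is the Rosenblatt process.

Call $H$ *critical* if $H=1-1/(2j)$ for some integer $j\ge2$.

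**Theorem 2 (fluctuations).** *The map $h\mapsto\Lambda(h)$ is $C^j$ whenever $j(1-H)<1$. Define $\mathcal E_T$ by*
$$\kappa(\Phi_T)=\sum_{j=0}^{J}\frac1{j!}\,D^j\Lambda(0)\big[W_T^{(j)}\big]+\mathcal E_T .$$

*(a) If $H$ is not critical, then $\|\mathcal E_T\|_2=O(\sqrt T)$ and $\mathcal E_T/\sqrt T$ converges in law to a centred Gaussian vector. If $H$ is critical, then $\|\mathcal E_T\|_2=O(\sqrt{T\log T})$.*

*(b) Let $0\ne\ell\in\mathfrak a^*$. If $r$ is the least integer in $[1,J]$ with $D^r(\ell\circ\Lambda)(0)\ne0$, then*
$$\frac{\ell(\kappa(\Phi_T)-T\Lambda)}{T^{1-r(1-H)}}\ \Longrightarrow\ \frac1{r!}D^r(\ell\circ\Lambda)(0)\big[W_1^{(r)}\big].$$
*If there is no such $r$ and $H$ is not critical, then $\ell(\kappa(\Phi_T)-T\Lambda)/\sqrt T$ has a nondegenerate Gaussian limit. This is always the case when $H\le1/2$.*

Section 8 gives a $2\times2$ example with a non-Gaussian limit.

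### Nonautonomous linear equations

Let $\mathcal U$ be the space of paths $e:[0,1]\to\mathbb R^m$ with $e(0)=0$ and $e'\in C_c^\infty(0,1)$. If $H<1/2$, we also require $e(1)=0$.

Fix $\beta\in(1-H,1]$ and $R<\infty$. Let $\mathcal C$ be the set of coefficient tuples on $[0,1]$ with $\|A_0\|_\infty\le R$ and $\|A_i\|_{C^\beta}\le R$ for $i\geq1$. It is compact when $A_0$ carries the weak-$*$ topology and the other coefficients carry the uniform topology.

A $\mathfrak g$-valued tuple is *controllable* if, at some Lipschitz driving path $w$, the differential of $w\mapsto\Phi_1\in G$ maps $\mathcal U$ onto the tangent space.

**Theorem 3.** *(a) For every equation (1), all the $\lambda_k$ are almost surely constant, and Lyapunov regularity has probability $0$ or $1$.*

*(b) Suppose the tuples $(A_i(n+\cdot))_i$, $n\ge0$, lie in $\mathcal C$, and their traceless parts lie in a compact set $\mathcal K$ of tuples controllable in $SL_d$. Put $\bar H=\max(H,1/2)$. Then $\log s_k(\Phi_t)-\mathbb E\log s_k(\Phi_t)$ is $O(t^{\bar H})$ in $L^2$ and $o(t)$ almost surely. Moreover, almost surely,*
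$$\lambda_k=\limsup_{t\to\infty}\frac1t\,\mathbb E\log s_k(\Phi_t),\qquad \lambda_k-\lambda_{k+1}\ge\gamma(H,\mathcal K)>0 .$$
*The system is almost surely regular if and only if all $d$ of these upper limits are limits.*

Given the bounds defining $\mathcal C$, the controllability hypothesis holds in each of the following cases (Section 3).

1. The traceless parts of $(A_1(t),\dots,A_m(t))$ stay in a compact set of tuples generating $\mathfrak{sl}_d$. The drift $A_0$ is arbitrary.
2. The coefficients are uniformly close to a constant tuple $(A_0,\dots,A_m)$ generating $\mathfrak{sl}_d$. Here $m=1$ is allowed.

### Nonlinear equations

On $\mathbb R^d$ or $\mathbb T^d$, $d\geq2$, consider
$$dx=f_0(x)\,dt+\sum_{i=1}^m f_i(x)\,dB^i. \tag{2}$$
We assume that the $f_i$ are smooth and that solutions do not explode for any geometric rough driver. This holds, for example, if $f_i\in C_b^\infty$.

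A *stationary solution* is a two-sided solution that is stationary jointly with the increments of $B$, and for which $(x_s)_{s\le0}$ is conditionally independent of $B$ given $(B_s)_{s\le0}$ (compare [Ha]). Let $\Phi_t$ be the Jacobian of the flow along it. We assume $\mathbb E\sup_{0\le t\le1}\log^+\|\Phi_t^{\pm1}\|<\infty$, which is automatic on $\mathbb T^d$. Then $\lambda_k=\lim t^{-1}\log s_k(\Phi_t)$.

Let $\mathfrak L$ be the span of all iterated brackets of $f_0,\dots,f_m$ of length at least two, together with $f_1,\dots,f_m$ if $H\ge1/2$. Let $\mathcal O$ be the open set of points $x$ at which
$$\Big\{\big(f(x),\,Df(x)-\tfrac1d\operatorname{div}f(x)\,\mathrm{Id}\big):f\in\mathfrak L\Big\}=\mathbb R^d\times\mathfrak{sl}_d .$$

**Theorem 4.** *The spectrum of any such stationary solution is almost surely simple on the event $\{x_0\in\mathcal O\}$. In particular, if the $f_i$ are divergence free on $\mathbb T^d$ and $\mathcal O$ has full measure, then $\lambda_1>0$ for almost every initial point and noise path.*

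For an ergodic stationary solution, it therefore suffices to check the bracket condition at one point of the support of the law of $x_0$.

### Method

We write fBm exactly as a sum of i.i.d. smooth bumps and an independent remainder that carries all the memory. Given the remainder, the dynamics is Markov but not stationary. We then use estimates for matrix products that need no stationarity, and no bound on the intervening matrices. They give the gaps, and show that $\kappa(\Phi_{s,t})$ is additive up to an error bounded in $L^2$. A Wiener chaos analysis of these errors at all dyadic scales gives Theorem 2.

Throughout, $c$, $C$ and the constants in $\lesssim$ are positive and independent of time.

## 2. Fractional noise

### Rough path facts

Fix $p>1/H$ sufficiently close to $1/H$. Let $\Omega_p$ be the closure of the lifts of smooth paths on $[0,1]$ in the $p$-variation rough path metric. For $H>1/2$, its elements are ordinary paths. Write $T_w$ for translation by $w$, and $\mathbf B_n$ for the lift of $B_{n+\cdot}-B_n$. We use the following standard facts [FV, Chapters 9–11 and 15].

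**(R1)** $\mathbf B_0$ is the limit in probability of the lifts of the piecewise linear interpolations of $B$. It has full support in $\Omega_p$, and its norm has all moments.

**(R2)** For some $q'<2$ with $1/p+1/q'>1$, the Cameron–Martin space of $B|_{[0,1]}$ is contained in the $q'$-variation closure $\mathcal V$ of the smooth paths starting at $0$. Translation is continuous on $\mathcal V\times\Omega_p$. For a Cameron–Martin path $w$, the lift of $B+w$ is almost surely $T_w\mathbf B_0$.

**(R3)** Let $e_1,\dots,e_D$ be smooth paths and $y\cdot e=\sum_a y_ae_a$. The time-one solution driven by $T_{y\cdot e}\mathbf z$ is $C^1$ in $y$. The solution and this derivative are jointly continuous in $y$, $\mathbf z$, the initial point and, for (1), the tuple in $\mathcal C$.

For the last assertion, treat the coefficients as additional Young drivers. Convergence in $\mathcal C$ implies convergence of $\int A_0$ in $r$-variation for all $r>1$, and of the other $A_i$ for all $r>1/\beta$.

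**(R4)** For coefficients in $\mathcal C$ and $0\le s\le t\le1$, we have $\log\|\Phi_{s,t}^{\pm1}\|\le C(1+\|\mathbf B_0\|_{p\text{-var}}^p)$.

### Correlations between intervals

For a compactly supported step function $f$, put $B(f)=\int f\cdot dB$. Then
$$\mathbb EB(f)^2=c_H\int|\hat f(\omega)|^2|\omega|^{1-2H}d\omega.$$
By Plancherel and Cauchy–Schwarz, each $u\in C_c^1(\mathbb R;\mathbb R^m)$ determines a unique variable $\zeta(u)$ in the first chaos with
$$\mathbb E\,\zeta(u)B(f)=\int u\cdot f,\qquad \|\zeta(u)\|_2^2\lesssim\int|\hat u(\omega)|^2|\omega|^{2H-1}d\omega<\infty. \tag{3}$$
Extending $C^1$ functions from $[0,1]$ to functions supported in $[-1,2]$, we obtain
$$\Big|\int_0^1u\cdot f\Big|\lesssim\|u\|_{C^1[0,1]}\|B(f)\|_2\qquad(\operatorname{supp}f\subset[0,1]). \tag{4}$$

Let $\mathcal H_I$ and $\mathcal F_I$ be the Gaussian space and the $\sigma$-field generated by the increments in an interval $I$. By (4) and scaling, there are $\zeta_I^1,\dots,\zeta_I^m\in\mathcal H_I$ with $\mathbb E\,\zeta_I^iB(f)=\int f^i$ for all $f$ supported in $I$. They satisfy $\|\zeta^i_I\|_2=c|I|^{1-H}$.

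Let $\theta_t$ be the time shift. Define operators $\Gamma_k$ on $\mathcal H_{[0,1]}$ by $\langle\Gamma_kX,X'\rangle=\mathbb E[X\,\theta_kX']$, and put $r_k=\|\Gamma_k\|\le1$.

**Lemma 5.** *We have $\Gamma_k=\Gamma_k'+\Gamma_k''$, where $\Gamma_k'$ is a multiple of $\sum_i\zeta^i_{[0,1]}\otimes\zeta^i_{[0,1]}$ and*
$$\|\Gamma_k'\|\lesssim(1+|k|)^{2H-2},\qquad\|\Gamma_k''\|\lesssim(1+|k|)^{2H-3}.$$

*Proof.* For $|k|\le1$, take $\Gamma'_k=0$. For $|k|\ge2$,
$$\langle\Gamma_kB(f),B(g)\rangle=H(2H-1)\iint f(s)\cdot g(t)\,|k+t-s|^{2H-2}\,ds\,dt.$$
Replace the kernel by $|k|^{2H-2}$ to define $\Gamma'_k$. The difference of the kernels and its derivatives $\partial_s$, $\partial_t$, $\partial_s\partial_t$ are $O(|k|^{2H-3})$. Apply (4) in each variable. ∎

Let $F,F'\in L^2(\mathcal F_{[0,1]})$ have Wiener chaos kernels $f_j,f_j'$, normalised so that $\|F\|_2^2=\sum_j\|f_j\|^2$. Then
$$\mathbb E[F\,\theta_kF']=\sum_{j\geq 0}\langle\Gamma_k^{\otimes j}f_j,f_j'\rangle. \tag{5}$$
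Hence the correlation of $F$ and $\theta_kF'$ is at most $r_k$ in absolute value. Also $\sum_{|k|<n}r_k\lesssim n^{2\bar H-1}$. This follows from Lemma 5 if $H\ne1/2$, and from $r_k=0$ for $k\neq0$ if $H=1/2$.

Using self-similarity, we conclude that
$$\Big\|\sum_{k=1}^nF_k\Big\|_2^2\lesssim n^{2\bar H-1}\sum_{k=1}^n\|F_k\|_2^2 \tag{6}$$
whenever $I_1,\dots,I_n$ are consecutive intervals of any common length and the $F_k\in L^2(\mathcal F_{I_k})$ are centred.

### Extracting independent bumps

**Lemma 6.** *Let $e_1,\dots,e_D\in\mathcal U$. For some $\varepsilon>0$, on an extension of the probability space,*
$$dB_t=dZ_t+\varepsilon\sum_{n\in\mathbb Z}\xi_n\cdot e'(t-n)\,dt,$$
*where the $\xi_n$ are i.i.d. standard Gaussian vectors in $\mathbb R^D$, independent of the Gaussian process $Z$. The construction commutes with integer shifts. Moreover,*
$$\tfrac34\operatorname{Var}B(f)\le\operatorname{Var}Z(f)\le\operatorname{Var}B(f),$$
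*and the conditional law of $\xi_0$ given $B$ is a nondegenerate Gaussian.*

*Proof.* Put $\zeta_{n,a}=\zeta(e_a'(\cdot-n))$, and let $\mathsf G$ be the Gram matrix of this family. We first show that $\mathsf G$ is bounded on $\ell^2$. Let $u=\sum y_{n,a}e_a'(\cdot-n)$ be a finite sum.

If $H\ge1/2$, the integral in (3) is $\lesssim\|u\|_{L^2}^2+\|u'\|_{L^2}^2$. If $H<1/2$, then $u=v'$ with $v=\sum y_{n,a}e_a(\cdot-n)$, where each $e_a$ is supported in $(0,1)$. The integral is then $\lesssim\|v\|_{L^2}^2+\|v'\|_{L^2}^2$. Different $n$ give disjoint supports, so both bounds are $\lesssim\sum y_{n,a}^2$.

Choose $\varepsilon$ with $\varepsilon^2\|\mathsf G\|\le1/4$. Take a standard Gaussian array $\eta$ independent of everything else, and set
$$\xi=\varepsilon\zeta+(\mathrm{Id}-\varepsilon^2\mathsf G)^{1/2}\eta.$$
Then $\xi$ has identity covariance, and $\mathbb E\,B(f)\xi_{n,a}=\varepsilon\int f\cdot e_a'(\cdot-n)$.

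Define $Z$ by the formula in the statement. Then $B(f)-Z(f)$ is the orthogonal projection of $B(f)$ onto the span of $\xi$, which proves independence. This projection has variance
$$\varepsilon^2\sum_{n,a}\langle B(f),\zeta_{n,a}\rangle^2\le\tfrac14\operatorname{Var}B(f).$$
Finally, the conditional covariance of $\xi$ given $B$ is $\mathrm{Id}-\varepsilon^2\mathsf G\ge\frac34\mathrm{Id}$. ∎

Put $\mathbf Z_n=T_{-\varepsilon\xi_n\cdot e}\mathbf B_n$. By (R1) and (R2), it is the limit of the lifted interpolations of $Z$. It is therefore a function of the increments of $Z$ on $[n,n+1]$. It has full support, because $\mathbf B_n$ does and $\xi_n$ can be arbitrarily small conditionally on $B$.

## 3. Controllability and regeneration

The next lemma is a standard consequence of Krener's accessibility argument.

**Lemma 7.** *Let $V_0,\dots,V_m$ be smooth vector fields on a manifold, with no explosion under Lipschitz controls. Suppose that their brackets of length at least two, together with $V_1,\dots,V_m$ if $H\ge1/2$, span the tangent space at $z_0$. Consider*
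$$dz=V_0(z)\,dt+\sum_iV_i(z)\,dw^i$$
*started at $z_0$. At some Lipschitz $w$, the differential of $w\mapsto z_1$ maps $\mathcal U$ onto the tangent space.*

*Proof.* First let $H\ge1/2$, and adjoin time as a coordinate. The fields $X_u=\partial_t+V_0+\sum u^iV_i$, $u\in\mathbb R^m$, are bracket generating at $(z_0,0)$. Let $n$ be the dimension of the enlarged manifold. By [Kr], there are $u_1,\dots,u_n$ such that
$$(t_1,\dots,t_n)\mapsto e^{t_nX_{u_n}}\cdots e^{t_1X_{u_1}}(z_0,0)$$
has rank $n$ at some positive times with sum less than $1$.

The differences of consecutive partial derivatives are $n-1$ independent vectors. They are the transports of $X_{u_k}-X_{u_{k+1}}\in\operatorname{span}(V_1,\dots,V_m)$ from the switching times. Extend this control to $[0,1]$, and let $\mathcal J_{t,1}$ be the linearised flow. It follows that the vectors $\mathcal J_{t,1}V_i(z_t)$, for $0<t<1$ and $i\ge1$, span the tangent space.

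The differential in direction $e$ is $\sum_i\int_0^1\mathcal J_{t,1}V_i(z_t)\,de^i_t$, and the integrands are continuous. Taking for $e'$ approximate Dirac masses proves surjectivity.

If $H<1/2$, adjoin coordinates $y\in\mathbb R^m$ and apply the same argument to $V_0$ and $V_i+\partial_{y_i}$. The new component of the differential is $e(1)$. Restricting to $e(1)=0$ therefore gives a surjection onto the original tangent space. ∎

Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, every constant tuple generating a semisimple $\mathfrak g$ is controllable. Controllability is an open condition by (R3), which gives case 2 after Theorem 3.

For case 1, the rescaled tuple $(\epsilon A_0(\epsilon\,\cdot),A_1(\epsilon\,\cdot),\dots,A_m(\epsilon\,\cdot))$ tends to $(0,A_1(0),\dots,A_m(0))$ as $\epsilon\to0$. Its traceless part is therefore controllable for small $\epsilon$. Run the corresponding control and variations on $[0,\epsilon]$, and keep them constant afterwards.

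### Regeneration

We treat the linear and nonlinear equations together. One time step has the form
$$(x_{n+1},g_n)=\Psi\big(a_n,x_n,T_{\varepsilon\xi_n\cdot e}\mathbf Z_n\big).$$
For (1), $a_n$ is the coefficient tuple, $x$ is absent, and $g_n=\Phi_{n,n+1}\in G$. For (2), $a_n$ is absent and $g_n\in SL_d$ is the Jacobian normalised to determinant one.

Suppose that at $(a^*,x^*,w)$ the differential in the directions $e_1,\dots,e_D$ is onto. Then there are neighbourhoods $\mathcal N$ of $a^*$, $U$ of $x^*$ and $O$ of the lift of $w$ such that
$$\operatorname{Law}\Psi(a,x,T_{\varepsilon\xi_0\cdot e}\mathbf z)\ge c_0\,\mu\otimes\nu\qquad(a\in\mathcal N,\ x\in U,\ \mathbf z\in O). \tag{7}$$
Here $c_0>0$, $\mu$ is a probability measure, and $\nu$ is normalised Haar measure on a nonempty relatively compact open subset of $G$.

To see this, select coordinates of $\xi_0$ on which the differential is invertible, and treat the other variables as parameters. By (R3) and the inverse function theorem, a small ball is mapped diffeomorphically, with bounded Jacobian, onto a set containing a fixed open set. This holds uniformly for nearby parameters, and gives (7).

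For a compact set $\mathcal K$ of controllable tuples, a finite cover provides one family $e_1,\dots,e_D$ that works throughout $\mathcal K$. A second finite cover then gives (7) at every step $n$, with a common $c_0$ and with $(O_n,\nu_n)$ chosen deterministically from a finite list. In the nonlinear case we use a single triple $(U,O,\nu)$.

We now apply Nummelin splitting [Nu]. Let $\upsilon_n$ be new independent uniform variables on $[0,1]$. Let $\mathcal G_0$ be a $\sigma$-field that contains $\sigma(Z,x_0)$ and is independent of $(\xi_n,\upsilon_n)_{n\ge0}$. In the linear case take $\mathcal G_0=\sigma(Z)$.

When $x_n\in U$ and $\mathbf Z_n\in O_n$, let $\psi_n\le1$ be the density of the right side of (7) with respect to the left side, at $(a_n,x_n,\mathbf Z_n)$. Define
$$\chi_n=\mathbf 1\{x_n\in U,\ \mathbf Z_n\in O_n,\ \upsilon_n\le\psi_n(x_{n+1},g_n)\},\qquad S_n=\sum_{k=0}^{n-1}\chi_k .$$
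Given $\mathcal G_0$ and the earlier steps, the event $\chi_n=1$ has probability $c_0\mathbf 1\{x_n\in U,\mathbf Z_n\in O_n\}$. On this event, $(x_{n+1},g_n)$ has law $\mu\otimes\nu_n$. Later transitions do not involve $g_n$. This proves:

**(S)** *Conditionally on $\mathcal G_0$, on all $x_n$ and $\chi_n$ with $n\geq 0$, and on those $g_n$ with $\chi_n=0$, the remaining $g_n$ are independent with laws $\nu_n$.*

## 4. Products with arbitrary intervening matrices

Let $G=K\exp(\mathfrak a)N$ be an Iwasawa decomposition, and define $\sigma(g)\in\mathfrak a$ by $g\in Ke^{\sigma(g)}N$. We use the standard inequalities
$$|\sigma(g)|\le|\kappa(g)|,\qquad|\kappa(g_1gg_2)-\kappa(g)|\le|\kappa(g_1)|+|\kappa(g_2)|. \tag{8}$$
For a simple restricted root $\alpha$, put $\rho_\alpha=(\frac12\dim\mathfrak g_\alpha+\dim\mathfrak g_{2\alpha})\alpha$. For $SL_d$, the quantities $\rho_\alpha(\kappa(g))$ are $\frac12\log(s_k(g)/s_{k+1}(g))$.

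**Proposition 8.** *Fix finitely many measures, each a normalised Haar measure on a nonempty relatively compact open subset of $G$. Let $u_1,\dots,u_n$ be independent with laws in this list. Let $b_0,\dots,b_n\in G$ be arbitrary, and put $g=b_nu_n\cdots b_1u_1b_0$. There are positive constants, independent of $n$ and of the $b_k$, such that:*

*(a) $\mathbb E\,e^{-\rho_\alpha(\kappa(g))}\le Ce^{-\delta n}$ for every simple root $\alpha$;*

*(b) $\|\kappa(b_1u_1b_0)-\kappa(b_1)-\kappa(b_0)\|_2\le C$ and $\|\sigma(b_1u_1b_0)-\kappa(b_1)-\sigma(b_0)\|_2\le C$;*

*(c) $\operatorname{Var}\ell(\sigma(g))\ge cn|\ell|^2$ for every $\ell\in\mathfrak a^*$.*

Part (a) applies Furstenberg's unitary representation method [Fu] along the fibres of a flag bundle. Such fibres were used, with entropy methods, in [Ls, BDQ]. Part (b) is a version of the gluing lemma of [AFGQ].

*Proof.* For each $\nu$ in the list, choose normalised Haar measure $\nu'$ on a smaller open set whose closure lies in the original one. There are $c_1\in(0,1)$ and a neighbourhood $\mathcal W$ of the identity, invariant under conjugation by $K$, such that
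$$\nu\ge c_1\operatorname{Law}(u'y)\qquad(u'\sim\nu',\ y\in\mathcal W). \tag{9}$$
By averaging, this also holds for a random $y\in\mathcal W$ independent of $u'$.

**(a)** Let $P=M\exp(\mathfrak a)N$ be the minimal parabolic subgroup. Let $Q\supset P$ be the parabolic subgroup with Lie algebra $\operatorname{Lie}(P)+\mathfrak g_{-\alpha}+\mathfrak g_{-2\alpha}$. For $SL_d$, $Q/P$ is the circle of $k$-planes lying between a fixed $(k-1)$-plane and a fixed $(k+1)$-plane.

An element of $Me^aN$ has Jacobian $e^{-2\rho_\alpha(a)}$ at the base point of $Q/P$. The unitary quasi-regular representation $\pi$ of $Q$ on $L^2(Q/P)$ is therefore left translation on the functions on $Q$ satisfying
$$F(xy)=e^{-\rho_\alpha(a)}F(x)\qquad(y\in Me^aN), \tag{10}$$
with the norm of $L^2(K\cap Q)$.

Let $\varrho$ be a probability measure on $Q$, compactly supported in $\mathcal W$, with a continuous density that is positive at the identity. Since $P$ is amenable, $\pi$ is weakly contained in the regular representation of $Q$. The identity component of $Q$ is not amenable, since it has a noncompact simple quotient. The Kesten criterion [BHV, Appendices F and G] thus gives $\|\pi(\varrho)\|<1$.

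Now consider continuous functions $F$ on all of $G$ satisfying (10). Put $F_x=F(x\,\cdot)|_Q$. For $z\in Q$ we have $F_{xz}=\pi(z)^{-1}F_x$, so $\|F_x\|$ depends only on $xQ$. As $G=KQ$, we can define
$$|||F|||=\sup_{x\in G}\|F_x\|=\sup_{k\in K}\|F_k\|.$$
Every left translation by an element of $G$ is an isometry for this norm.

Let $\mathcal TF(x)=\int F(ux)\,d\nu(u)$, and fix $k\in K$. Apply (9) with $y=kzk^{-1}$ and $z\sim\varrho$, so that $u'yk=u'kz$. This gives
$$(\mathcal TF)_k=c_1\int\pi(\varrho)^*F_{u'k}\,d\nu'(u')+\int F_{uk}\,d\tilde\nu_k(u),$$
where $\tilde\nu_k$ is a positive measure of mass $1-c_1$. Hence
$$|||\mathcal TF|||\le e^{-\delta}|||F|||,\qquad e^{-\delta}=1-c_1+c_1\|\pi(\varrho)\|<1 .$$

The function $F^0=e^{-\rho_\alpha\circ\sigma}$ satisfies (10) and equals $1$ on $K$, so $|||F^0|||=1$. The function $x\mapsto\mathbb EF^0(gx)$ is obtained from $F^0$ by left translations and $n$ averaging operators. Its norm is therefore at most $e^{-\delta n}$. Averaging over the cosets of $K\cap Q$ gives
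$$\mathbb E\int_Ke^{-\rho_\alpha(\sigma(gk))}\,dk\le e^{-\delta n}.$$

It remains to bound the integral below by $ce^{-\rho_\alpha(\kappa(g))}$. By bi-$K$-invariance, we may take $g=e^a$ with $a\in\mathfrak a^+$. For $k$ in a fixed small neighbourhood of the identity, write $k=\bar ny$, with $\bar n$ in the opposite unipotent group and $y\in P$, both bounded. The conjugate $e^a\bar ne^{-a}$ is bounded uniformly in $a\in\mathfrak a^+$. Thus $\sigma(e^ak)=a+O(1)$ on this neighbourhood, which proves (a).

**(b)** There are finitely many irreducible real representations of $G$ whose highest restricted weights $\varpi$ span $\mathfrak a^*$. With suitable Euclidean norms,
$$\log\|x\|=\varpi(\kappa(x)),\qquad\log|xv_+|=\varpi(\sigma(x)),$$
where $v_+$ is a unit highest weight vector [BQ].

Let $v$ be a top right singular vector of $b_1$. For any unit vector $v_0$, put $v'=b_0v_0/|b_0v_0|$. Then
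$$|\langle v,u_1v'\rangle|\le\frac{|b_1u_1b_0v_0|}{\|b_1\|\,|b_0v_0|}\le\|u_1\|\le C.$$
By irreducibility, the analytic functions $u\mapsto\langle v,uv'\rangle$ are nonzero. As $v,v'$ range over unit vectors, they form a compact subset of a finite-dimensional space. The standard sublevel set estimate for such families [KM, §3] gives $\nu\{|\langle v,uv'\rangle|<t\}\le Ct^c$ uniformly. Hence $\log|\langle v,u_1v'\rangle|$ is bounded in $L^2$.

Taking for $v_0$ a top right singular vector of $b_0$, and using submultiplicativity for the upper bound, gives the first estimate. Taking $v_0=v_+$ gives the second.

**(c)** Construct the $u_i$ successively. Suppose the product to the right of $u_i$ lies in $ke^sN$, with $k\in K$. By (9), with probability $c_1$ we may take $u_i=u'ke^{a_i}k^{-1}$, where $u'\sim\nu'$ and $a_i$ is independent and uniform in a small ball of $\mathfrak a$. Otherwise we sample $u_i$ from the residual law, which depends on the preceding steps only through $k$.

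In the first case, the next product lies in $b_iu'k\,e^{s+a_i}N$. So $a_i$ is added to the $\mathfrak a$-component and has no effect on any later $K$-component. Consequently
$$\sigma(g)=\Sigma+\sum_i\epsilon_ia_i,$$
where the $\epsilon_i$ are Bernoulli variables of mean $c_1$ and the i.i.d. sequence $(a_i)$ is independent of $(\Sigma,(\epsilon_i))$. Conditioning on the latter pair proves (c). ∎

## 5. Proofs of Theorems 1 and 3

**Proposition 9.** *Suppose the coefficients of (1) on each $[n,n+1]$ lie in a compact set $\mathcal K$ of controllable $\mathfrak g$-valued tuples. Put $X_{s,t}=\kappa(\Phi_{s,t})$. With constants depending only on $H$ and $\mathcal K$,*
$$\mathbb E\,\alpha(X_{0,t})\ge ct-C\quad\text{for every simple root }\alpha, \tag{11}$$
$$\|X_{s,u}-X_{s,t}-X_{t,u}\|_2\le C\quad(0\le s\le t\le u), \tag{12}$$
$$\operatorname{Var}\ell(X_{0,n})\ge(cn-C)|\ell|^2. \tag{13}$$

*Proof.* By (R4), the variables $D_k=\sup_{k\le s\le t\le k+1}|X_{s,t}|$ have moments of all orders, bounded uniformly in $k$. Since $\mathbf Z_k$ has full support and there are finitely many sets $O_k$, we have $\mathbb P(\mathbf Z_k\in O_k)\ge c$. Thus $\mathbb ES_n\ge cn$.

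By (S), Proposition 8(a) and Jensen's inequality,
$$\mathbb E\rho_\alpha(X_{0,n})\ge\delta\,\mathbb ES_n-C.$$
Together with (8), this proves (11).

We next bound the waiting time for a regeneration. We use the Gaussian Hölder inequality of [CDP, Theorem 1]: if the covariance of a centred Gaussian vector $(Y_1,\dots,Y_n)$ is at most $r$ times its block diagonal part, then
$$\mathbb E\prod_k F_k(Y_k)\le\prod_k\|F_k(Y_k)\|_r\qquad(F_k\ge0).$$
For bounded $F_k$, it extends to infinite-dimensional blocks by martingale convergence.

By (6) and Lemma 6, this inequality applies to $n$ consecutive blocks of increments of $Z$, with $r=Cn^{2\bar H-1}\ge1$. Since $(1-c_0)^r\le1-c_0$, the probability of no regeneration in these blocks is
$$\mathbb E\prod_k\big(1-c_0\mathbf 1_{O_k}(\mathbf Z_k)\big)\le(1-c)^{n/r}\le\exp(-c'n^{2-2\bar H}).$$

Let $\tau$ be the first integer $k\ge t$ with $\chi_k=1$, and put $D^*=\sum_{k=\lfloor t\rfloor}^\tau D_k$. Then
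$$\|D^*\|_2\le\sum_{k\ge\lfloor t\rfloor}\|D_k\|_4\,\mathbb P(\tau\ge k)^{1/4}\le C.$$
If $\tau+1>u$, the expression in (12) is at most $2D^*$ by (8). Otherwise,
$$\Phi_{s,u}=\Phi_{\tau+1,u}\,g_\tau\,\Phi_{s,\tau}.$$
Given $Z$, $\tau$ and the $\xi_k$ with $k\ne\tau$, the outer factors are fixed and $g_\tau$ has law $\nu_\tau$. By Proposition 8(b), $X_{s,u}$ equals $X_{\tau+1,u}+X_{s,\tau}$ up to an error bounded in $L^2$. By (8), these two terms differ from $X_{t,u}$ and $X_{s,t}$ by at most $D^*$ each. This proves (12).

The same argument with $s=t=0$, using the second estimate of Proposition 8(b), gives $\|\sigma(\Phi_n)-X_{0,n}\|_2\le C$. By (S) and Proposition 8(c), $\operatorname{Var}\ell(\sigma(\Phi_n))\ge c|\ell|^2\mathbb ES_n$. This proves (13). ∎

**Proof of Theorem 1.** The constant tuple is controllable. Divide (11) by $t$ and let $t\to\infty$ to get $\alpha(\Lambda)>0$ for every simple root. ∎

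**Proof of Theorem 3(a).** The time-reversed Mandelbrot–Van Ness representation realises $B$ from a Brownian motion $\mathsf W$ by
$$B_t-B_s=c\int\Big[(u-s)_+^{H-1/2}-(u-t)_+^{H-1/2}\Big]\,d\mathsf W_u\qquad(s<t).$$
The increments of $B$ after time $n$ depend only on those of $\mathsf W$ after time $n$. By Kolmogorov's zero–one law, the intersection of the completed $\sigma$-fields $\mathcal F_{[n,\infty)}$ is trivial.

We have $\Phi_t=\Phi_{n,t}\Phi_n$ with $\Phi_n$ invertible. So the $\lambda_k$ and $\liminf t^{-1}\log\det\Phi_t$ can be computed from $(\Phi_{n,t})_{t\geq n}$ alone. The event $\{\lambda_k<a\}$ says that there exist $d-k+1$ independent vectors with growth rates less than $a$. It is a projection of a measurable set, and so belongs to the completion of $\mathcal F_{[n,\infty)}$. This holds for every $n$, so all these quantities are almost surely constant. ∎

**Proof of Theorem 3(b).** The trace parts multiply $\Phi_{s,t}$ by a positive scalar whose logarithm is additive in time. Hence (11) and (12) hold for $X_{s,t}=(\log s_k(\Phi_{s,t}))_k$. Define $D_k$ using this $X$.

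*Concentration.* For an interval $I$ with halves $I',I''$, put
$$R_I=X_I-X_{I'}-X_{I''}.$$
It is $\mathcal F_I$-measurable and bounded in $L^2$. Bisect $[0,T]$ repeatedly until the pieces have length in $[1,2)$. Then $X_{0,T}$ is the sum of the $X_I$ over the final pieces and of the $R_I$ over all earlier levels. By (6), the centred sum at a level with $2^l$ intervals has norm $O(2^{l\bar H})$. Summing over levels gives
$$\|X_{0,T}-\mathbb EX_{0,T}\|_2\lesssim T^{\bar H}.$$

Take $T_i=i^b$, where $b$ is an integer with $2b(1-\bar H)>1$. By Borel–Cantelli, $X_{0,T_i}-\mathbb EX_{0,T_i}=o(T_i)$ almost surely. Between $T_i$ and $T_{i+1}$, $X_{0,t}$ changes by at most $\sum_{T_i\le k<T_{i+1}}D_k$. This sum has $L^2$ norm $O(T_i/i)$, so it too is almost surely $o(T_i)$. Hence $X_{0,t}-\mathbb EX_{0,t}=o(t)$ almost surely.

*Identification of the exponents.* The min–max principle gives $\lambda_k\ge\limsup t^{-1}\log s_k(\Phi_t)$.

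For the converse, put $\mathsf m(\Phi)=\sum_{i\ge k}\log s_i(\Phi)$. This is the minimum, over subspaces $V$ of dimension $d-k+1$, of the logarithmic volume expansion $\log\det(\Phi|_V)$. Set
$$\Delta_n(V)=\log\det(\Phi_n|_V)-\mathsf m(\Phi_n)\ge0 .$$
For each integer $L$, choose a minimiser $V_L$ for $\Phi_L$. Volume expansion is multiplicative, so for $n\le L$,
$$\Delta_n(V_L)\le\mathsf m(\Phi_L)-\mathsf m(\Phi_{n,L})-\mathsf m(\Phi_n).$$
By (12), $\mathbb E\sum_{n\le L}n^{-2}\Delta_n(V_L)^2\le C$.

By Fatou's lemma and compactness of the Grassmannian, almost surely some limit point $V$ of the $V_L$ satisfies $\sum_n n^{-2}\Delta_n(V)^2<\infty$. In particular $\Delta_n(V)=o(n)$.

The singular values of $\Phi_n|_V$ dominate $s_k(\Phi_n),\dots,s_d(\Phi_n)$ respectively. Therefore
$$\log\|\Phi_n|_V\|\le\log s_k(\Phi_n)+\Delta_n(V).$$
Since $D_n=o(n)$ almost surely, we conclude that $\lambda_k=\limsup t^{-1}\log s_k(\Phi_t)$.

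Concentration now gives the stated formula, and (11) gives the gaps. Finally, for finitely many bounded functions, the sum of the upper limits equals the lower limit of the sum exactly when each function converges. This is the regularity criterion. ∎

## 6. Proof of Theorem 2

For $F\in L^2(\mathcal F_I)$, the Cameron–Martin formula gives the expectation of $F$ when $B_t$ is replaced by $B_t+ht$:
$$\mathbb E_hF=\mathbb E\Big[F\exp\big(h\cdot\zeta_I-\tfrac12\|h\cdot\zeta_I\|_2^2\big)\Big].$$
It is smooth in $h$, and
$$\big|D_h^j\mathbb E_hF|_{h=0}\big|\lesssim|I|^{j(1-H)}\|F\|_2 . \tag{14}$$
Call $F$ *flat* if $\mathbb E_hF=O(|h|^{J+1})$ as $h\to0$. The next lemma extends the Breuer–Major theorem [BM] to flat functionals, which may have Hermite rank one.

**Lemma 10.** *Let $F\in L^2(\mathcal F_{[0,L]})$ be flat. If $H$ is not critical, then*
$$\Big\|\sum_{k=0}^{n-1}\theta_{kL}F\Big\|_2^2\le Cn\|F\|_2^2,$$
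*with $C$ independent of $L$. The sum divided by $\sqrt n$ converges in law to a centred Gaussian, with convergence of variances. If $H$ is critical, the bound holds with $n\log(2n)$ in place of $n$.*

*Proof.* By self-similarity, take $L=1$. Put $\zeta=\zeta_{[0,1]}$ and $\mathcal Z=\operatorname{span}(\zeta^1,\dots,\zeta^m)$. In terms of the symmetric chaos kernels,
$$\mathbb E_hF=\sum_j\frac{\langle f_j,(h\cdot\zeta)^{\otimes j}\rangle}{\sqrt{j!}}.$$
By polarisation, flatness means that $f_0=0$ and $f_j\perp\mathcal Z^{\otimes j}$ for $1\le j\le J$. For these $j$, $(\Gamma_k')^{\otimes j}f_j=0$. Thus (5) gives
$$|\mathbb E\,F\theta_kF|\lesssim\big(\|\Gamma_k''\|+r_k^{J+1}\big)\|F\|_2^2 .$$
The first term is summable in $k$. The second is summable if $H$ is not critical, and is $O(1/|k|)$ otherwise. This proves the bounds and the convergence of variances.

Each chaos component of $F$ is flat. By the variance bound, it suffices to prove the central limit theorem when $F$ has finitely many components. We use the fourth moment theorems of Nualart–Peccati and Peccati–Tudor [NP, Chapters 5 and 6]. They state that a vector of multiple Wiener integrals with converging covariances is asymptotically Gaussian if all nontrivial self-contractions of its kernels tend to zero.

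For $f=f_j$ and $1\le r<j$, we must therefore show that
$$\sum_{0\le a,b,a',b'<n}\big\langle\theta_af\otimes_r\theta_bf,\ \theta_{a'}f\otimes_r\theta_{b'}f\big\rangle=o(n^2). \tag{15}$$
Each summand contracts four copies of $f$ placed at the vertices of a square. The edges $ab$ and $a'b'$ each carry $r$ operators $\Gamma$. The edges $aa'$ and $bb'$ each carry $j-r$. Such a contraction is bounded by $\|f\|^4$ times the product of the operator norms.

If $j>J$, then $\sum_k r_k^j<\infty$. In this case (15) follows from the usual Breuer–Major estimate [NP, proof of Theorem 7.2.4]:
$$\sum_{0\le a,b,a',b'<n} r_{a-b}^{\,r}\,r_{a'-b'}^{\,r}\,r_{a-a'}^{\,j-r}\,r_{b-b'}^{\,j-r}=o(n^2).$$

If $j\le J$, expand every $\Gamma$ as $\Gamma'+\Gamma''$. A term vanishes if some vertex meets only operators $\Gamma'$, because $f\perp\mathcal Z^{\otimes j}$. In a surviving term, the edges carrying a $\Gamma''$ cover all four vertices, so they include two opposite edges. The bounds on these two edges are summable. Summing over them leaves at most
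$$C\sum_{0\le a,a'<n}(1+|a-a'|)^{2H-2}=o(n^2).$$
This proves (15). ∎

We keep the notation $X_I$ and $R_I$ of Section 5, now with $X=\kappa(\Phi)$.

**Step 1: regularity of $\Lambda$.** The tuples $(A_0+\sum h^iA_i,A_1,\dots,A_m)$ all generate $\mathfrak g$. Hence (12) holds locally uniformly in $h$.

Put $\phi_T(h)=\mathbb E_hX_{0,T}$. By stationarity,
$$\phi_{2T}(h)-2\phi_T(h)=\mathbb E_hR_{[0,2T]}.$$
Applying (14) to the system with parameter $h$, we see that the $j$th derivative of this function is $O(T^{j(1-H)})$, locally uniformly in $h$. Divide by $2T$ and sum over $T,2T,4T,\dots$. When $j(1-H)<1$, the resulting series converge. Therefore $\Lambda=\lim\phi_T/T$ is $C^j$, and
$$\big|T^{-1}D^j\phi_T(0)-D^j\Lambda(0)\big|\lesssim T^{j(1-H)-1}. \tag{16}$$

**Step 2: removing the Hermite terms.** The variable $W_I^{(j)}$ is $\mathcal F_I$-measurable and additive in $I$. Its definition gives
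$$\|W_I^{(j)}\|_2=c_j|I|^{1-j(1-H)},\qquad\mathbb E_hW_I^{(j)}=|I|\,h^{\otimes j}.$$
For $F\in L^2(\mathcal F_I)$, define
$$\Pi_IF=\frac1{|I|}\sum_{j=0}^J\frac1{j!}\big(D_h^j\mathbb E_hF|_{h=0}\big)\big[W_I^{(j)}\big].$$
Then $F-\Pi_IF$ is flat. By (14), the operators $\Pi_I$ are bounded on $L^2$, uniformly in $I$.

Put $Y_I=X_I-\Pi_IX_I$, and define $\mathcal E_I$ as in Theorem 2 with $I$ in place of $[0,T]$. By (16),
$$\|\mathcal E_I-Y_I\|_2\le C. \tag{17}$$

For the halves $I',I''$ of $I$, stationarity and the additivity of $W^{(j)}$ give
$$\Pi_I(X_{I'}+X_{I''})=\Pi_{I'}X_{I'}+\Pi_{I''}X_{I''}.$$
Consequently $Y_I-Y_{I'}-Y_{I''}=R_I-\Pi_IR_I$. This variable is flat and bounded in $L^2$.

Suppose $H$ is not critical, and divide $I$ into $2^l$ equal intervals $I_a$. Applying Lemma 10 at each level of bisection gives
$$\Big\|Y_I-\sum_aY_{I_a}\Big\|_2\lesssim2^{l/2}. \tag{18}$$
Choose the $I_a$ to have length in $[1,2)$, and apply Lemma 10 also to $\sum_a Y_{I_a}$. With (17), this gives $\|\mathcal E_T\|_2\lesssim\sqrt T$ for $T\geq1$. For critical $H$, the same argument gives $O(\sqrt{T\log T})$.

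**Step 3: the Gaussian limit.** Let $H$ be noncritical. Fix $L\ge1$ and put $n=\lfloor T/L\rfloor$. The binary expansion of $n$ splits $[0,T]$ into $O(\log n)$ intervals of distinct lengths $2^lL$, and one interval shorter than $L$. By (12), $\mathcal E$ is additive up to a bounded $L^2$ error at each cut. Hence (17) and (18) give
$$\Big\|\mathcal E_T-\sum_{k=0}^{n-1}\theta_{kL}Y_{[0,L]}\Big\|_2\le C(\sqrt n+\sqrt L),$$
with $C$ independent of $L$.

Divide by $\sqrt T$ and apply any $\ell\in\mathfrak a^*$. As $T\to\infty$, the sum has a centred Gaussian limit by Lemma 10, and the error is asymptotically at most $C|\ell|/\sqrt L$. The standard deviations of these Gaussian limits therefore converge as $L\to\infty$. It follows that $\ell(\mathcal E_T)/\sqrt T$ has a centred Gaussian limit, with convergence of variances. The Cramér–Wold theorem completes the proof of (a).

**Step 4: the limit laws.** If $r$ exists as in (b), the term of order $r$ dominates the later terms and $\mathcal E_T$ in $L^2$. Self-similarity gives the stated limit. If there is no such $r$, then $\ell(\mathcal E_T)=\ell(\kappa(\Phi_T)-T\Lambda)$, and its limiting variance is positive by (13). ∎

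## 7. Proof of Theorem 4

Let $\mathcal P=\sigma(x_s,B_s:s\le0)$. We first show that the next block of noise has full support given the past.

**Lemma 11.** *If $E\in\mathcal P$ has positive probability and $O'\subset\Omega_p$ is nonempty and open, then $\mathbb P(E,\mathbf B_0\in O')>0$.*

*Proof.* Choose a countable set $\mathcal D\subset C_c^\infty((0,2);\mathbb R^m)$ whose restrictions to $[0,1]$ are dense in $\mathcal V$. By (R2), the event
$$\{T_w\mathbf B_0\in O'\text{ for some }w\in\mathcal D\}$$
is unchanged if $w$ ranges over all of $\mathcal V$. It is therefore invariant under Cameron–Martin shifts. It has positive probability by (R1), and hence probability one by the Gaussian zero–one law.

Put $E'=\{\mathbb P(E\mid B_s,\,s\le0)>0\}$, and suppose $\mathbb P(E,\mathbf B_0\in O')=0$. The conditional independence in the definition of a stationary solution gives $\mathbb P(E',\mathbf B_0\in O')=0$.

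By (3), each $w\in\mathcal D$ is a Cameron–Martin path for the two-sided process, and it does not change the past. Thus $\mathbb P(E',T_w\mathbf B_0\in O')=0$. Taking the union over $\mathcal D$ gives $\mathbb P(E')=0$, a contradiction. ∎

Fix $k<d$ and let $E=\{\lambda_k=\lambda_{k+1}\}$. This event is shift invariant. Approximating it by events that depend on a finite time window, and shifting these into the past, shows that $E\in\mathcal P$ up to a null set. Suppose that $\mathbb P(E,x_0\in\mathcal O)>0$.

The position and the normalised Jacobian together solve an equation with vector fields
$$\tilde f_i(x,g)=\Big(f_i(x),\ \big(Df_i(x)-\tfrac1d\operatorname{div}f_i(x)\,\mathrm{Id}\big)g\Big).$$
The lift $f\mapsto\tilde f$ preserves brackets. So Lemma 7 applies at $(x,\mathrm{Id})$ for every $x\in\mathcal O$.

Countably many of the resulting neighbourhoods $U$ from (7) cover $\mathcal O$. Choose one with $\mathbb P(E,x_0\in U)>0$, and carry out the corresponding constructions of Sections 2 and 3. Take
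$$\mathcal G_0=\sigma\big(Z,(\xi_n)_{n<0},(x_s)_{s\le0}\big).$$
The past of $B$ is a function of $Z$ and $(\xi_n)_{n<0}$. Given that past, $(x_s)_{s\le0}$ is independent of $(Z,\xi)$. Hence $\mathcal G_0$ contains $\mathcal P$ and is independent of $(\xi_n,\upsilon_n)_{n\ge0}$, as required.

Choose a nonempty open $O'$ such that $T_{-\varepsilon y\cdot e}O'\subset O$ for all small $y$. By Lemma 11, $\mathbb P(E,x_0\in U,\mathbf B_0\in O')>0$. Given $(x,B)$, the variable $\xi_0$ is a nondegenerate Gaussian. Therefore
$$\mathbb P(E,\chi_0=1)=c_0\,\mathbb P(E,\ x_0\in U,\ \mathbf Z_0\in O)>0 .$$
The sequence $(\chi_n)$ is stationary jointly with the solution and the noise increments. By Birkhoff's theorem, $S_n/n$ converges to a limit $\bar S$ with
$$\mathbb E[\mathbf 1_E\bar S]=\mathbb P(E,\chi_0=1)>0 .$$

On the other hand, (S) and Proposition 8(a) give
$$\mathbb E\Big[e^{\delta S_n}\big(s_{k+1}(\Phi_n)/s_k(\Phi_n)\big)^{1/2}\Big]\le C .$$
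By Markov's inequality and Borel–Cantelli, the variable in brackets is eventually at most $n^2$. Hence $\lambda_k-\lambda_{k+1}\ge2\delta\bar S$ almost surely. This forces $\bar S=0$ on $E$, a contradiction.

For divergence-free fields on $\mathbb T^d$, take $x_0$ uniform and independent of $B$. The flow preserves volume, so this defines a stationary solution, and $\sum_k\lambda_k=0$. Simplicity then implies $\lambda_1>0$. ∎

## 8. Two examples

**Chaotic fractional transport.** On $\mathbb T^2$, consider
$$dx=f_0(x)\,dt+\binom{\sin x_2}{0}dB^1+\binom{\cos x_2}{0}dB^2+\binom{0}{\sin x_1}dB^3+\binom{0}{\cos x_1}dB^4,$$
where $f_0$ is any smooth divergence-free field.

The noise fields are Hamiltonian, and $\{e^{ik\cdot x},e^{il\cdot x}\}=-(k_1l_2-k_2l_1)e^{i(k+l)\cdot x}$. Brackets of lengths two and three therefore give the Hamiltonians with frequencies $(1,1)$, $(1,0)$ and $(0,1)$.

At the origin, the 2-jets of $\sin x_1$, $\sin x_2$, $\cos x_1$, $\cos x_2$ and $\cos(x_1+x_2)$ span all 2-jets modulo constants. By translation invariance, $\mathcal O=\mathbb T^2$. Thus $\lambda_1>0$ for every $H\in(1/4,1)$ and every such $f_0$.

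**A transition at $H=3/4$.** Take $m=1$ and
$$A_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad A_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
These matrices generate $\mathfrak{sl}_2$, and $\Phi$ is the transfer matrix of a continuum Ising chain in a fractional random field. Conjugation by $A_0$ and the symmetry of $B$ show that $\lambda_1(h)$ is even.

By the Feynman–Kac formula, the entries of $\Phi_n$ with drift $h$ are positive, with sum
$$2e^n\,\mathbf E_\varsigma\exp\int_0^n\varsigma_t\,(dB_t+h\,dt).$$
Here $\varsigma$ is a stationary $\pm1$-valued process that flips at rate one. The second $h$-derivative of the logarithm of this sum is the Gibbs variance of $\int_0^n\varsigma_t\,dt$.

Given the spins at integer times, the unit intervals are independent under the Gibbs measure. So for $|h|\le1$, this variance is at least $\sum_{k<n}v_k$. Here $v_k>0$ is the minimum of the conditional variance on $[k,k+1]$, taken over the four boundary conditions and $|h|\le1$. The $v_k$ are identically distributed.

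Taking expectations, dividing by $n$ and letting $n\to\infty$ shows that $\lambda_1(h)-\frac12h^2\,\mathbb Ev_0$ is convex on $[-1,1]$. For $H>1/2$ we therefore have $\lambda_1'(0)=0$ and $\lambda_1''(0)>0$.

By Theorem 2, $\log\|\Phi_T\|-\lambda_1T$ has a nondegenerate Gaussian limit on the scale $\sqrt T$ when $1/4<H<3/4$. When $H>3/4$, it has a Rosenblatt limit on the scale $T^{2H-1}$.
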